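\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=25mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\newcommand{\e}{\varepsilon}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\ft}{\mathfrak t}
\newcommand{\one}{\mathbf 1}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\title{Collapse of the Drude weight in weakly non-integrable\\ quantum spin chains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Breaking the integrability of a quantum spin chain is conjectured to destroy its Drude weight at positive temperature. We prove a weak-coupling form of this conjecture. We consider the XXZ chain with anisotropy $\lambda$, perturbed by a translation invariant, finite range interaction of strength $\e$ among three or more spins, with $|\lambda|\le\e^{1+\vartheta}$. For an explicit class of such interactions, and at every positive temperature, the canonical Drude weight tends to zero as $\e\to0$, although it is positive for the free chain. More precisely, in the thermodynamic limit and for arbitrarily long times on the scale $\e^{-2}$, the conserved quantities of the free chain relax according to a linearized kinetic equation with many-particle collisions. Only energy and magnetization survive. The proof combines an a priori bound on the exact dynamics, a renormalized branching expansion, and analytic continuation.
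\end{abstract}

\section{Introduction}

The Drude weight measures the part of a current that never relaxes. At {\it zero temperature} it is robust. Building on the renormalization group analysis of Benfatto and Mastropietro, Mastropietro and Porta \cite{MP} proved that the canonical Drude weight of a weakly interacting XXZ chain stays positive under small non-integrable perturbations.

At {\it positive temperature} the opposite is expected. Castella, Zotos and Prelov\v sek \cite{CZP} conjectured that ballistic transport is a feature of integrable chains, and that it disappears when integrability is broken. On the integrable side, one conserved quantity overlapping with the current gives a lower bound, and such quantities are known for the XXZ chain \cite{ZNP,Pr,PI}. The non-integrable side requires an {\it upper} bound, which has to take all conserved quantities into account. Theorems excluding conserved quantities of finite range \cite{Sh} do not provide one. This side of the conjecture is the problem left open in \cite{MP}; see \cite{Rev} for a review.

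The expected mechanism is the golden rule \cite{JHR,FGV}. A perturbation of size $\e$ should turn the Drude peak into a peak of width $\e^2$, whose shape is given by a collision operator. For a cosine band in one dimension, two colliding fermions generically keep or exchange their momenta, and relaxation is due to collisions of three or more particles \cite{LFG}.

To bound the Drude weight in this way, one has to control the dynamics for {\it arbitrarily many} collision times. For lattice fermions, a program to derive the kinetic description was formulated by Lukkarinen and Spohn \cite{LS1}, following their work on the nonlinear Schr\"odinger equation \cite{LS2}. Madsen, Nam, Spohn and Tran \cite{MNST} recently proved the predicted damping of equilibrium correlations, in dimension $d\ge4$ and for short kinetic times. Long kinetic times have been reached for classical particles and waves in higher dimensions \cite{BGSS,DH,DHM}. None of these results applies to a quantum spin chain.

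In this paper we derive the kinetic description, for all kinetic times, for a class of translation invariant spin chains with interactions among $m\ge3$ spins. As a consequence, their positive temperature Drude weight tends to zero with the strength of the perturbation. An example is the XX chain perturbed by $\e\sum_xS^3_xS^3_{x+2}S^3_{x+4}$. The result is weaker than the full conjecture in two respects. We do not prove that the Drude weight is exactly zero at fixed $\e$. Also, the two-spin interaction has to be smaller than the perturbation, so the two-spin perturbations of \cite{MP} are not covered. The reason is explained in Remark \ref{rem:two}.

The proof follows the degree of an evolved observable, seen as a polynomial in the fermionic fields. The degree grows like the population of a branching process. We solve the resolvent equation approximately, keeping $\sqrt{\log(1/\e)}$ branchings. The main difficulty is to show that the discarded terms do not come back. We do this by an a priori bound on the {\it exact} resolvent, which loses only logarithms. The branching expansion beats these logarithms when the Laplace parameter is a large multiple of $\e^2$, and positivity of the spectral measure then gives all times.

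Several ingredients come from earlier work. Resolvent hierarchies graded by the degree, and the replacement of a branching followed by a recombination with a self-energy, are used for stochastic models in \cite{LQSY,CGT}. Damped propagators appear in \cite{EY}, and the invariance of the equilibrium state is used to reach long times in \cite{BGSS}. Our a priori bound is a smoothing estimate in the sense of Kato \cite{Ka}, in dyadic norms like those of \cite{AH}. For Wick polynomials of interacting states see \cite{LM,LP}.

Section \ref{sec:model} defines the model and the Drude weights, and Section \ref{sec:coll} the collision operator. Section \ref{sec:main} contains the main results. In Section \ref{sec:strategy} we reduce them to three propositions, which are proved in Sections \ref{sec:exact} and \ref{sec:branch}. Section \ref{sec:concl} contains the conclusions. Phase space estimates are proved in Appendix \ref{app:A}, and collision invariants are classified in Appendix \ref{app:B}.

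\section{The chain and its transport coefficients}\label{sec:model}

Let $L$ be even, and let $x$ run over $\mathbb Z/L\mathbb Z$. Fix an integer $m\ge3$. The Hamiltonian is $\cH=\cH_0+\e\cV$, with $\e>0$ and
\begin{equation}
\cH_0=-\sum_x\big(S^1_xS^1_{x+1}+S^2_xS^2_{x+1}+\lambda S^3_xS^3_{x+1}\big),\qquad
\cV=\sum_x\sum_{r_1<\dots<r_m}\alpha(r)\,S^3_{x+r_1}\cdots S^3_{x+r_m}.
\end{equation}
The couplings $\alpha(r)$ are real, and only finitely many are nonzero. We fix an inverse temperature $0\le\beta<\infty$ and a number $0<\vartheta\le1$, and we assume throughout:
\begin{itemize}
\item[(A)] $|\lambda|\le\e^{1+\vartheta}$. If $\beta>0$, then $\alpha(r)=0$ unless all the $r_a$ are even.
\end{itemize}
As in \cite{MP}, we pass to Jordan--Wigner fermions with periodic boundary conditions. Then $S^3_x=a^+_xa^-_x-\frac12$ and
\[
\cH_0=\Delta-\lambda\sum_xS^3_xS^3_{x+1},\qquad
\Delta=-\sum_k\cos k\;\hat a^+_k\hat a^-_k,\qquad
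\hat a^\pm_k=L^{-1/2}\sum_xe^{\pm ikx}a^\pm_x .
\]
We write $\langle\cdot\rangle$ for the Gibbs state of $\cH$, $\langle\cdot\rangle^0$ for that of $\Delta$, and $O(t)=e^{i\cH t}Oe^{-i\cH t}$. The free Fermi function is $\rho(k)=(1+e^{-\beta\cos k})^{-1}$. Since $\rho(k)+\rho(k+\pi)=1$, we have $\langle a^+_xa^-_y\rangle^0=\frac12\delta_{x,y}$ whenever $x-y$ is even. Hence (A) implies that $\cV$ is Wick ordered with respect to $\langle\cdot\rangle^0$.

For a real trigonometric polynomial $f$, the observable $F_f=\sum_kf(k)\hat a^+_k\hat a^-_k$ is a local conserved quantity of the free chain. The total spin current of $\cH$ is $J=F_v$, with $v(k)=\sin k$. We shall study
\begin{equation}
C_{f,L}(t):=\frac1L\big(\langle F_fF_f(t)\rangle-\langle F_f\rangle^2\big)=\int e^{i\omega t}\,d\mu_{f,L}(\omega),
\end{equation}
where $\mu_{f,L}$ is a positive measure. By the Kubo formula, the conductivity at adiabatic parameter $\eta>0$ is $H_L(\eta)/\eta$, with
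\begin{equation}
H_L(\eta):=\frac iL\int_{-\infty}^0e^{\eta t}\langle[J(t),J]\rangle\,dt-\frac1L\langle\Delta\rangle .
\end{equation}
The {\it canonical} and the {\it thermal} Drude weights are
\begin{equation}
D_\beta:=\limsup_{\eta\to0^+}\limsup_{L\to\infty}|H_L(\eta)|,\qquad
D^{\rm(Th)}_\beta(f):=\lim_{\eta\to0^+}\limsup_{L\to\infty}\int\frac{\eta^2}{\eta^2+\omega^2}\,d\mu_{f,L}(\omega).
\end{equation}
The second is the Abel mean of $\Re C_{f,L}$, and it remains meaningful at $\beta=0$. The definition of $D_\beta$ in \cite{MP} also contains a time cutoff and a momentum, both removed at fixed $\eta$. By the Lieb--Robinson bound \cite{LR}, they can be removed before $L\to\infty$, as we have done.

\section{The collision operator}\label{sec:coll}

On functions of the momentum we use the scalar product $(f,h)=\int\frac{dk}{2\pi}\,\rho(1-\rho)\,\bar fh$. A collision takes momenta $k'=(k'_1,\dots,k'_m)$ to momenta $k=(k_1,\dots,k_m)$, with $\sum k_a=\sum k'_a$ modulo $2\pi$. We integrate over such pairs with the normalized Haar measure. The amplitude and the energy balance are
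\[
U(k,k')=\sum_r\alpha(r)\det(e^{-ik_ar_b})\det(e^{ik'_ar_b}),\qquad E=\sum_a(\cos k'_a-\cos k_a).
\]
Let $\cR$ be the smooth manifold of {\it regular collisions}: those with $E=0$ whose $2m$ velocities $v(k_a),v(k_a')$ are all distinct. The linearized collision operator $\cC$ is defined by
\begin{equation}\label{eq:C}
(f,\cC f):=\frac{\pi}{(m!)^2}\int_{\cR}\delta(E)\,|U|^2\prod_a\big(1-\rho(k_a)\big)\rho(k'_a)\;\Big|\sum_a\big(f(k_a)-f(k'_a)\big)\Big|^2 .
\end{equation}
To identify its kernel we use the following condition.
\begin{itemize}
\item[(B)] $U\ne0$ almost everywhere on $\cR$.
\end{itemize}

\begin{prop}\label{prp:inv}
The operator $\cC$ is bounded and nonnegative. Under {\rm(B)}, its kernel is spanned by $1$ and $\cos k$. Condition {\rm(B)} holds whenever exactly one coupling $\alpha(r)$ is nonzero.
\end{prop}

The proof is given in Appendix \ref{app:B}.

\section{Relaxation of the current and collapse of the Drude weight}\label{sec:main}

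All limits $\e\to0$ below are uniform in $|\lambda|\le\e^{1+\vartheta}$.

\begin{thm}{\bf(Kinetic limit.)}\label{thm:kin}
Assume {\rm(A)}. For every real trigonometric polynomial $f$ and every $\tau_0<\infty$,
\begin{equation}
\lim_{\e\to0}\limsup_{L\to\infty}\sup_{|\tau|\le\tau_0}\big|C_{f,L}(\e^{-2}\tau)-(f,e^{-|\tau|\cC}f)\big|=0 .
\end{equation}
\end{thm}

\begin{thm}{\bf(Collapse of the Drude weight.)}\label{thm:drude}
Assume {\rm(A)}. For every $s>0$,
\begin{equation}\label{eq:peak}
\lim_{\e\to0}\limsup_{L\to\infty}\big|H_L(\e^2s)-\beta s\,(v,(s+\cC)^{-1}v)\big|=0 .
\end{equation}
Assume also {\rm(B)}, and let $P$ be the orthogonal projection on the span of $1$ and $\cos k$. Then
\begin{equation}\label{eq:collapse}
\limsup_{\e\to0}D^{\rm(Th)}_\beta(f)\le\|Pf\|^2,\qquad\qquad\lim_{\e\to0}D_\beta=0 .
\end{equation}
\end{thm}

For comparison, at $\e=\lambda=0$ one has $D^{\rm(Th)}_\beta(f)=\|f\|^2$ and $D_\beta=\beta\|v\|^2$, which is positive for $\beta>0$.

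\begin{proof}[Proof of Theorem \ref{thm:drude}]
By Theorem \ref{thm:kin}, the measures $\mu_{f,L}$, in the variable $\omega/\e^2$, converge weakly to the measure with Fourier transform $(f,e^{-|\tau|\cC}f)$. Hence
\[
\int\frac{(\e^2s)^2}{(\e^2s)^2+\omega^2}\,d\mu_{f,L}\longrightarrow s\,(f,(s+\cC)^{-1}f).
\]
The integral defining $D^{\rm(Th)}_\beta$ is increasing in $\eta$, so we may bound it by its value at $\eta=\e^2s$. Letting $\e\to0$ and then $s\to0$ gives the first claim in \eqref{eq:collapse}, by Proposition \ref{prp:inv}.

Set $\theta(\omega)=2\tanh(\beta\omega/2)/\omega\le\beta$. The KMS relation $d\mu_{v,L}(-\omega)=e^{-\beta\omega}d\mu_{v,L}(\omega)$ gives
\[
H_L(\eta)=d_L+\int\frac{\eta^2}{\eta^2+\omega^2}\,\theta\,d\mu_{v,L},\qquad d_L=-\frac{\langle\Delta\rangle}L-\int\theta\,d\mu_{v,L}.
\]
As $L\to\infty$ and then $\e\to0$, the last integral tends to $\beta\|v\|^2$. By \eqref{eq:cum} below, $-\langle\Delta\rangle/L$ tends to $\int\frac{dk}{2\pi}\rho\cos k$, which equals $\beta\|v\|^2$ after an integration by parts. Thus $d_L\to0$, and \eqref{eq:peak} follows. Finally $D_\beta\le\limsup_L|d_L|+\beta D^{\rm(Th)}_\beta(v)$, and $Pv=0$ because $v$ is odd.
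\end{proof}

\section{Proof of the kinetic limit}\label{sec:strategy}

Set $\ell=\log(1/\e)$. Constants $C$ may depend on $\beta,m,\alpha$, on the test functions, and on a parameter $s\ge1$ introduced below. We write $\Lambda$ for any quantity bounded by $C\ell^{C_0}$, where $C_0$ depends {\it only on $m$}. We write $X\prec Y$ if $X\le\e^{-o(1)}Y$. All polynomials in the fields will have degree $n\le5m\sqrt\ell$, so that $(n\Lambda)^{Cn}\prec1$.

\subsection{Kernels and commutators}

A {\it leg} is a pair $p=(k,\sigma)$, with $\sigma=\pm$. It stands for the field $\hat a(p)=\hat a^\sigma_k$, and it has charge $\sigma$, momentum $\sigma k$, frequency $e(p)=-\sigma\cos k$ and velocity $v(p)=\sin k$. Its conjugate is $\bar p=(k,-\sigma)$. We put $\kappa=k$ if $\sigma=+$, and $\kappa=\pi-k$ if $\sigma=-$. For both charges we then have $e=-\cos\kappa$ and $v=\sin\kappa$. Also set
\[
w(p)=\langle\hat a(\bar p)\hat a(p)\rangle^0=(1+e^{-\beta e(p)})^{-1},\qquad\bar w(p)=w(\bar p)=1-w(p).
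\]

For even $n$, let $\cF_n$ be the Hilbert space of antisymmetric functions of $n$ legs with zero total charge and momentum, with norm
\[
\|\psi\|^2=n!\int|\psi|^2\prod_iw(p_i).
\]
The integral includes the sum over charges, and momenta are integrated with the normalized Haar measure. A kernel which is not antisymmetric is identified with its antisymmetrization. In finite volume, integrals are replaced by Riemann sums. There we define
\[
\Phi^0(\psi)=L^{1-n/2}\sum\psi(p_1,\dots,p_n):\!\hat a(p_1)\cdots\hat a(p_n)\!:\,,
\]
with Wick ordering in the free state, so that $\langle\Phi^0(\psi)^*\Phi^0(\psi)\rangle^0=L\|\psi\|^2$. We identify a function $h(k)$ with the kernel $\frac12\sigma h(k)\in\cF_2$ of $F_h$. This is consistent with the scalar product of Section \ref{sec:coll}.

By (A), $\cV=\Phi^0(W)$, where $W$ is an antisymmetric trigonometric polynomial of $2m$ legs. Wick's theorem gives
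\[
[\Delta,\Phi^0(\psi)]=\Phi^0(L_0\psi),\qquad[\cV,\Phi^0(\psi)]=\sum_{j=1}^{2m}\Phi^0(A_j\psi),
\]
where $L_0$ is multiplication by $\sum_ie(p_i)$ and $A_j=\sum_{|T|=j}\pm A_T$. The operator $A_T$ removes the legs in $T$, integrating over their relative momenta. It creates $2m-j$ new legs with the same total charge and momentum. Its kernel is a constant multiple of
\begin{equation}\label{eq:wick}
W\cdot\Big(\prod_Tw-(-1)^j\prod_T\bar w\Big).
\end{equation}
Here $W$ is evaluated on the new legs and the conjugates of the removed ones. We call these $2m$ legs a {\it vertex}. Their total frequency $D$ is the change in $L_0$.

We write $A_+=A_1$ and $A_-=A_{2m-1}$. Let $a$ be the kernel of $A_+$, which turns a parent $p$ into $2m-1$ children. Left multiplication by $\cV$ is symmetric for the scalar product $\langle O^*O'\rangle^0$, so its parts with one and with $2m-1$ contractions are adjoint to each other. It follows that the kernels of $A_-$ and of $A_+^*$ are, respectively,
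\begin{equation}\label{eq:adj}
a_-=(2m-1)!\;\bar a\,\Big(\prod w+\prod\bar w\Big),\qquad a_*=(2m-1)!\;\bar a\,\frac{\prod w}{w(p)},
\end{equation}
with products over the children. Since $\bar w/w=e^{-\beta e}$, {\it these two kernels agree when $D=0$}.

The anisotropy term is $-\sum_xS^3_xS^3_{x+1}=c_L\Delta+\Phi^0(W')+{\rm const}$, where $W'$ has four legs and $c_L$ converges to some $c$. We denote by $A'_j$ the operators associated with $W'$, and set
\begin{equation}
\cL=(1+c\lambda)L_0+\e\sum_{j=1}^{2m-1}A_j+\lambda\sum_{j=1}^3A'_j .
\end{equation}
On $\cF_2$ we have $L_0h=A_2h=A_2'h=0$, because $w(p)+w(\bar p)=1$. Computing $[F_h,\cV]$ directly, we also find
\begin{equation}\label{eq:root}
A_+h=-W\sum_{i=1}^{2m}\sigma_ih(k_i).
\end{equation}

We shall use the following phase space estimates, proved in Appendix \ref{app:A}. Set $g(E)=(\e^2+|E|)^{-1}$.

\begin{lem}\label{lem:ps}
Fix the charges and the total momentum of $j$ legs, and let $E$ be their total frequency. The following bounds hold for the integral over the relative momenta, uniformly in $x\in\mathbb R$ and $\omega\ge\e^2$. Let $I=\one(|E-x|\le\omega)$.
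\begin{itemize}
\item[(i)] If $j=2$, then $\int I\le C(\omega/b)^{1/2}$, where $b=|\cos\frac{\kappa_1+\kappa_2}2|$.
\item[(ii)] If $j\ge2$ and $\delta>0$, then $\int I\,\one(|v(p_1)-v(p_2)|\ge\delta)\le C\omega/\delta$.
\item[(iii)] If $j=3$, then $\int I\sin^2\frac{\kappa_1-\kappa_2}2\le C\omega\ell$.
\item[(iv)] If $j=4$, then $\int I\le C\omega\ell^2$. If $j\ge5$, the law of $E$ has a bounded density.
\item[(v)] $\int g(E-x)$ is at most $C\e^{-1}b^{-1/2}$ if $j=2$, at most $C\e^{-1}$ if $j\ge3$, and at most $C\ell$ if $j\ge5$.
\end{itemize}
\end{lem}

\subsection{Three propositions}

For dyadic $\omega\in\{\e^2,2\e^2,4\e^2,\dots\}$, let $\Pi_\omega=\one(\omega/2<|L_0|\le\omega)$, except that $\Pi_{\e^2}=\one(|L_0|\le\e^2)$. There are $O(\ell)$ nonzero projections. Define
\[
\|\psi\|_*=\max_\omega\omega^{1/2}\|\Pi_\omega\psi\|,\qquad\|\psi\|_\dagger=\max_\omega\omega^{-1/2}\|\Pi_\omega\psi\| .
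\]
Then
\begin{equation}\label{eq:dual}
|(\psi,\psi')|\le C\ell\,\|\psi\|_*\|\psi'\|_\dagger,\qquad\|\psi\|_\dagger\le\e^{-1}\|\psi\| .
\end{equation}
We also need a seminorm. Let $\|\psi\|_\triangle$ be the norm, computed without antisymmetrizing, of the function obtained by integrating $|\psi|$ over the relative momenta of its first three legs. We set it to zero on $\cF_2$. Clearly $\|\psi\|_\triangle\le C\|\psi\|$.

The first proposition describes the exact resolvent through its components $u=(u_n)$. We write $(u,\psi)=\sum_n(u_n,\psi_n)$.

\begin{prop}{\bf(Hierarchy.)}\label{prp:hier}
Fix $s\ge1$ and $f$, and let $\e$ be small. Every sequence $L\to\infty$ has a subsequence for which there are $u_n\in\cF_n$, $n\le5m\sqrt\ell$, with $\|u_n\|\le C$ and
\begin{equation}\label{eq:lap}
(u_2,f)=\lim_L\;\e^2s\int_0^\infty e^{-\e^2st}\,C_{f,L}(t)\,dt .
\end{equation}
Moreover, for all $\ps i\in\cF_n$ with $n\le4m\sqrt\ell$,
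\begin{equation}\label{eq:hier}
\big|(u,(\e^2s-i\cL)\psi)-\e^2s\,(f,\psi)\big|\le\Lambda\e^2\|\psi\|_\triangle+\e^{2+\vartheta/2}\|\psi\| .
\end{equation}
\end{prop}

\begin{prop}{\bf(A priori bound.)}\label{prp:apriori}
These vectors satisfy $\|u_n\|_*\le\Lambda\e$ for $n\le3m\sqrt\ell$.
\end{prop}

\begin{prop}{\bf(Approximate solution.)}\label{prp:approx}
For every $C_1$ there is $s_0$ with the following property. Let $s\ge s_0$, and let $h$ be a real trigonometric polynomial. Then there is a vector $\psi$ of degree at most $2m\sqrt\ell$, with component $h$ in $\cF_2$, whose components satisfy $\|\cdot\|\prec1$ and $\|\cdot\|_\triangle\prec\e^{1/2}$, and such that
\begin{equation}
(\e^2s-i\cL)\psi=\e^2(s+\cC)h+q+\sum_nr_n .
\end{equation}
Here $q\in\cF_2$ has norm $o(\e^2)$, and $r_n\in\cF_n$ satisfy $\sum_n\|r_n\|_\dagger\le C\e\ell^{-C_1}$.
\end{prop}

We first show that these statements imply the theorem.

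\begin{proof}[Proof of Theorem \ref{thm:kin}]
Apply \eqref{eq:hier} to the components of the vector $\psi$ of Proposition \ref{prp:approx}. The right sides add up to $o(\e^2)$. By \eqref{eq:dual} and Proposition \ref{prp:apriori},
\[
\sum_n|(u_n,r_n)|\le\Lambda\e^2\ell^{-C_1}.
\]
The power of $\ell$ in $\Lambda$ does not depend on $s$, so we can fix $C_1$ such that this is $o(\e^2)$. For $s\ge s_0$ we obtain
\[
(u_2,(s+\cC)h)\longrightarrow s\,(f,h)\qquad(\e\to0).
\]
The vectors $u_2$ are bounded and $h$ is arbitrary. Hence $u_2$ converges weakly to $s(s+\cC)^{-1}f$. By \eqref{eq:lap},
\begin{equation}\label{eq:stieltjes}
\lim_{\e\to0}\limsup_{L\to\infty}\Big|\int\frac{d\mu_{f,L}(\omega)}{s-i\omega/\e^2}-(f,(s+\cC)^{-1}f)\Big|=0\qquad(s\ge s_0).
\end{equation}
Also, the mass of $\mu_{f,L}$ tends to $\|f\|^2$, by \eqref{eq:norms} below.

Take any sequences $\e_i\to0$ and $\lambda_i$, and let $L_i$ grow so fast that the masses converge and \eqref{eq:stieltjes} holds along the sequence for all rational $s\ge s_0$. Consider the spectral measures in the variable $\omega/\e_i^2$. The Stieltjes transform of any vague limit is analytic in $\Re s>0$, so it equals $(f,(s+\cC)^{-1}f)$ there. The limit is therefore the measure with Fourier transform $(f,e^{-|\tau|\cC}f)$. Its mass is $\|f\|^2$, so no mass is lost. The convergence is thus weak, and the Fourier transforms converge locally uniformly.
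\end{proof}

\section{Bounds on the exact dynamics}\label{sec:exact}

\begin{proof}[Proof of Proposition \ref{prp:hier}]
We work in finite volume until the last step. At $\beta=0$ the two Gibbs states coincide, and all the corrections below vanish.

{\it Cumulants.} Let $\gamma_k$ be the equal-time cumulant of order $2k$ of $\langle\cdot\rangle$, minus that of $\langle\cdot\rangle^0$. Let $|\gamma_k|_{1,\infty}$ be its $\ell^1$ norm in position space with one point fixed. We use the following result of Salmhofer \cite[Theorem 1, and the remainder bound in Section 3]{Sa}. At fixed $\beta$, for small couplings and uniformly in $L$,
\[
|\gamma_k|_{1,\infty}\le(k!)^2C^k(\e+|\lambda|).
\]
After subtracting the term of first order in $(\e,\lambda)$, the same bound holds with $(\e+|\lambda|)^2$.

Since $\cV$ is Wick ordered, the term of first order in $\e$ vanishes unless $k=m$. Thus
\begin{equation}\label{eq:cum}
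|\gamma_m|_{1,\infty}\le C\e,\qquad|\gamma_k|_{1,\infty}\le(k!)^2C^k\e^{1+\vartheta}\quad(k\ne m).
\end{equation}

{\it Wick ordering in the interacting state.} Let $\zeta$ be Grassmann sources, and set $\mathcal W(\zeta)=\log\langle e^{\zeta\cdot a}\rangle$. Define $\Phi(\psi)$ like $\Phi^0(\psi)$, but with the Wick monomials generated by $e^{\zeta\cdot a-\mathcal W(\zeta)}$. These have zero expectation in every positive degree. We have
\[
\Phi(\psi)=\Phi^0(e^{-R}\psi),
\]
where $R=\sum_kR_k$ and $R_k$ removes $2k$ legs by contracting them with $\gamma_k$.

The expectation of a product of two generating functions is the exponential of $\mathcal W(\zeta+\zeta')-\mathcal W(\zeta)-\mathcal W(\zeta')$, plus a bilinear term due to the anticommutation relations. Hence $\langle\Phi(\psi)^*\Phi(\psi')\rangle$ is a sum over partitions of the legs in which every block meets both factors. By the Schur test, each block is a bounded operator between the corresponding $\ell^2$ spaces. The terms with no factor $\gamma_k$ give the free scalar product. There are at most $(Cn)^{Cn}$ other terms, where $n$ is the larger of the two degrees. Therefore
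\begin{equation}\label{eq:norms}
\big|L^{-1}\langle\Phi(\psi)^*\Phi(\psi')\rangle-(\psi,\psi')\big|\prec\e\,\|\psi\|\|\psi'\| .
\end{equation}

{\it The generator.} We have $[\cH,\Phi(\psi)]=\Phi(e^R\cL_0e^{-R}\psi)$, where $\cL_0=\cL+\e A_{2m}+\lambda A'_4$. The operator $R$ only removes legs. So the conjugation adds to $\cL_0$ the terms in which some of the created legs are contracted with cumulants $\gamma_k$, whose remaining legs are contracted with $\psi$.

Collect all the terms of $e^R\cL_0e^{-R}$ in which no created leg survives. Their coefficient with $n$ removed legs is the linear form $\psi\mapsto\langle[\cH,\Phi(\psi)]\rangle$ on arbitrary kernels of degree $n$. This form vanishes by stationarity, so these terms cancel. What is left is $\cL$, plus terms made of one vertex and at least one cumulant. Each of them has a connected, summable kernel, which is therefore bounded in momentum space.

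By \eqref{eq:cum}, all these terms together have norm $\prec\e^{2+\vartheta}$, except those made of $\e A_j$ and a single factor $\gamma_m$. Suppose that this factor is contracted with $t$ of the $2m-j$ created legs. Then $t\le2m-j-1$, so the term removes $j+2m-t\ge3$ legs of $\psi$. It involves at most $4m$ legs, and its kernel is $O(\e^2)$. It is therefore bounded by $\Lambda\e^2\|\psi\|_\triangle$.

{\it The resolvent.} The map ${\rm ad}_\cH=[\cH,\cdot\,]$ is self-adjoint for the scalar product $L^{-1}\langle O^*O'\rangle$. Set $\eta=\e^2s$, and define $u$ by
\[
(u,\psi)=L^{-1}\big\langle\Phi(f)^*\,\eta(\eta-i\,{\rm ad}_\cH)^{-1}\Phi(\psi)\big\rangle .
\]
The operator $\eta(\eta-i\,{\rm ad}_\cH)^{-1}$ is a contraction, so \eqref{eq:norms} gives $\|u_n\|\le C$. Since $\Phi(f)=F_f-\langle F_f\rangle$, the finite volume version of \eqref{eq:lap} holds. Inserting $(\eta-i\,{\rm ad}_\cH)\Phi(\psi)$ in place of $\Phi(\psi)$, and using \eqref{eq:norms} and the form of the generator, we get the finite volume version of \eqref{eq:hier}.

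Finally, on continuous kernels all the Riemann sums converge as $L\to\infty$. A diagonal argument gives a subsequence along which $(u,\psi)$ converges for every continuous $\psi$. The limit satisfies the same bounds, and they extend to $\cF_n$ by density.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prp:apriori}]
Let $A$ be any of the operators $A_j,A'_j$. We claim that
\begin{align}
\|A\Pi_\omega\|&\le\Lambda\omega^{1/2}&&\text{if $A$ removes at least three legs},\label{eq:K1}\\
\|\Pi_\omega A\|&\le\Lambda\omega^{1/2}&&\text{if $A$ creates at least three legs},\label{eq:K2}\\
\|\Pi_{\omega'}A'_2\Pi_\omega\|&\le\Lambda(\omega\omega')^{1/4}.\label{eq:K3}
\end{align}
Fix the legs on which $A_T$ does not act, and bound the remaining operator by its Hilbert--Schmidt norm. The projection confines the total frequency of the removed, or of the created, legs to an interval of length $2\omega$. For four or more legs we use Lemma \ref{lem:ps}(iv). Among three legs, two have the same charge. By antisymmetry, the kernel is then bounded by $C|\sin\frac{\kappa_1-\kappa_2}2|$ for these two, and we use (iii). For $A'_2$, the removed and the created pair have the same value of $b$. The factor in \eqref{eq:wick} satisfies
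\[
|w(p_1)+w(p_2)-1|\le C|e(p_1)+e(p_2)|\le Cb,
\]
so (i) gives \eqref{eq:K3}. The sums over $T$ and the factorials in the norms cost a fixed power of $n$. This proves the claim.

Set $X_n=\|u_n\|_*$ and $Y_n=\max_{n'\le n+2m}X_{n'}$. For $\omega>\e^2$, insert $\psi={\rm sign}(L_0)\Pi_\omega u_n$ in \eqref{eq:hier}. The term $L_0$ contributes at least $\frac\omega4\|\psi\|^2$. Every other operator in $\cL$ is covered by one of the three bounds:
\begin{itemize}
\item In case \eqref{eq:K1}, $|(u,A\psi)|\le\Lambda\omega^{1/2}\|\psi\|$.
\item In case \eqref{eq:K2}, summing over the dyadic frequencies of $u$ gives $|(u,A\psi)|\le\Lambda Y_n\|\psi\|$.
\item In case \eqref{eq:K3}, we use $\omega'^{1/4}\|\Pi_{\omega'}u_n\|\le CX_n^{1/2}$, and get $|(u,A'_2\psi)|\le\Lambda\omega^{1/4}X_n^{1/2}\|\psi\|$.
\end{itemize}
Since $\e\le\omega^{1/2}$, we conclude that
\[
\omega\|\Pi_\omega u_n\|\le\Lambda\e\big(\omega^{1/2}+Y_n+\omega^{1/4}X_n^{1/2}\big).
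\]
This also holds, trivially, for $\omega=\e^2$. Choose the $\omega$ at which the maximum defining $X_n$ is attained. Then $X_n\le C\omega^{1/2}$, and therefore $X_n\le\Lambda\e(1+Y_n/X_n)$. Thus, for one fixed $\Lambda$,
\[
X_n\le\Lambda\e+(\Lambda\e Y_n)^{1/2}.
\]
Let $x_i$ be the maximum of $X_n/(\Lambda\e)$ over $n\le4m\sqrt\ell-2mi$. Then $x_0\le\e^{-2}$ and $x_{i+1}\le1+\sqrt{x_i}$. After $O(\log\ell)$ steps we have $x_i\le4$, which proves the proposition.
\end{proof}

\section{The branching expansion}\label{sec:branch}

This section proves Proposition \ref{prp:approx}. Let $\delta=\e^{c_0}$, where $c_0>0$ is sufficiently small in terms of $m$ and $\vartheta$. In factors $\delta^{-C}$, the exponent depends only on $m$ and on the number of derivatives taken.

\subsection{The self-energy}

Let $0\le\chi\le1$ be a smooth symmetric function of the $2m$ velocities at a vertex. We take $\chi=0$ if two of them differ by at most $\delta$, and $\chi=1$ if they all differ by at least $2\delta$, with derivatives $O(\delta^{-C})$. Let $A^\chi$ be the operator $A_+$ with $a$ replaced by $a\chi$. Define
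\begin{equation}
\Sigma(p)=\int\frac{a_-a\,\chi}{0^+-iD},\qquad\Sigma'(p)=\int\frac{a_*a\,\chi^2}{0^+-iD},
\end{equation}
where we integrate over the children of $p$. The real parts only involve $D=0$. By \eqref{eq:adj} and Lemma \ref{lem:ps}(iv),
\begin{equation}\label{eq:Gamma}
0\le\Re\Sigma'\le\Re\Sigma\le\Gamma,
\end{equation}
where $\Gamma>0$ is independent of $\e$ and $s$.

We need an integration by parts over the relative momenta of $2m-1$ legs of a vertex. Let $B$ be a function supported in the support of $\chi$, with derivatives $O(\delta^{-C})$. On this support, the vector field
\[
Z=\frac{\partial_{\kappa_1}-\partial_{\kappa_2}}{v(p_1)-v(p_2)}
\]
satisfies $ZD=1$. Let $y=z-iD$, where $\Re z>0$ and the first two derivatives of $z$ are $O(\e^2\delta^{-C})$. For $Q$ analytic in the right half plane,
\begin{equation}\label{eq:ibp}
\int B\,Q'(y)=-\int{\rm div}\Big(\frac{BZ}{Zy}\Big)\,Q(y),\qquad Zy=-i+O(\e^2\delta^{-C}).
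\end{equation}

Take $Q=\log$. With $z\downarrow0$ constant, repeated use of \eqref{eq:ibp} shows that $\Sigma$ and $\Sigma'$ exist and have derivatives $O(\delta^{-C})$. Next, suppose that $\Re z\ge\e^2$ and $|z|\le\xi\le\Lambda$. Then
\begin{equation}\label{eq:bv}
\Big|\int\frac B{z-iD}-\int\frac B{0^+-iD}\Big|\le C\delta^{-C}\ell\,\xi .
\end{equation}
Indeed, the two divergences in \eqref{eq:ibp} differ by $O(\e^2\delta^{-C})$. The two logarithms differ by $O(\xi/|D|)$ for $|D|\ge2\xi$, and by $O(\ell+|\log|D||)$ otherwise. Since $D$ has a bounded density, \eqref{eq:bv} follows. Taking $z=\e^2$ and using Lemma \ref{lem:ps}(v), we also get $|\Sigma|\le C\ell$.

On $\cF_n$, we denote again by $\Sigma$ the multiplication by $\sum_i\Sigma(p_i)$, and similarly for $\Sigma'$. We set
\[
G=\big(\e^2(s+\Sigma)-iL_0\big)^{-1},\qquad\text{so that}\qquad|G|\le\Lambda\,g(L_0).
\]
The approximate solution is
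\begin{equation}\label{eq:psi}
\psi=\sum_{M=0}^K\psi_M,\qquad\psi_0=h,\qquad\psi_M=i\e\,GA^\chi\psi_{M-1},\qquad K=\lfloor\sqrt\ell\rfloor .
\end{equation}
In this section the index $M$ counts vertices: $\psi_M$ has degree $2+(2m-2)M$.

\subsection{Trees}

For $M\ge1$, the vector $\psi_M$ is a sum of kernels $\Psi_\ft$, indexed by trees $\ft$ with $M$ ordered vertices. The first vertex is given by \eqref{eq:root}. Each later vertex splits one of the legs present at that stage. The leaves of $\ft$ are the legs of $\Psi_\ft$. Both the number of trees and the factorials in the norms are $\prec1$, so it is enough to estimate one tree at a time.

Let $D_i$ and $\chi_i$ be the frequency and the cutoff of the $i$-th vertex, and let $E_i=D_1+\dots+D_i$. Then
\begin{equation}\label{eq:major}
|\Psi_\ft|\le(\Lambda\e)^M\prod_{i=1}^M\chi_i\,g(E_i).
\end{equation}
Define the measure $d\nu=\prod_i\chi_ig(E_i)\,dp$. Since $\e^2g^2\le g$,
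\begin{equation}\label{eq:nu}
|\Psi_\ft|^2\,dp\prec d\nu,\qquad g(E_M)^{-1}|\Psi_\ft|^2\,dp\prec\e^2\,d\nu .
\end{equation}
In each factor of $\nu$ we use
\[
g(E_i)\le C\int_{|x_i|\le CM}dx_i\;g(x_i)\,\e^{-2}\,\one(|E_i-x_i|\le\e^2).
\]
This bounds $\nu$ by a superposition, of total weight $\prec1$, of the measures
\[
d\nu_x=\one(|E_M-x_M|\le\e^2)\prod_i\e^{-2}\chi_i\,\one(|D_i-x_i+x_{i-1}|\le2\e^2)\,dp,\qquad x_0=0 .
\]

\begin{lem}\label{lem:tree}
Under $\nu_x$, the momentum of any leaf has density $\prec1$. Let $T$ be a set of at most $2m-1$ leaves, at most $2m-2$ of which belong to any one vertex. Then the momenta in $T$ have a joint density $\prec\delta^{-2m}$.
\end{lem}

\begin{proof}
Drop the first indicator function. What remains is a product over the vertices, including momentum conservation, with one integration per line. Integrate one vertex over $j$ of its lines, with the others fixed. By Lemma \ref{lem:ps}, the result is at most $C$ if $j\ge5$, at most $C\ell^2$ if $j=4$, and at most $C/\delta$ if $j\ge2$. In particular, starting from its ends, a branch can be integrated out at a cost $C$ per vertex. This proves the first claim.

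Now integrate out all the branches which do not contain leaves of $T$. Each remaining vertex has a number $d\ge2$ of lines leading to $T$, and $\sum(d-2)=|T|-2\le2m-3$. Single out a vertex with the largest $d$. Every other vertex has $d\le2m-2$, and we integrate it over its $2m-d$ unused lines. This costs $C\ell^2$ if $d=2$. Otherwise it costs $C/\delta$, which happens at most $2m-3$ times. Finally we integrate the distinguished vertex over all its lines which are not leaves in $T$. There are at least two of them, so the cost is $C/\delta$. The remaining integrations are trivial.
\end{proof}

\begin{lem}\label{lem:err}
The following bounds hold for $0\le M\le K$.
\begin{itemize}
\item[(a)] $\|\psi_M\|\prec1$, $\;\|\psi_M\|_*\prec\e$, $\;\|L_0\psi_M\|\prec\e$ and $\|\psi_M\|_\triangle\prec\e^{1/2}$.
\item[(b)] $\|(A_+-A^\chi)\psi_M\|_\dagger\prec\delta^{1/4}$.
\item[(c)] $\|A_j\psi_M\|_\dagger\prec\e^{1/2}\delta^{-m}$ for $2\le j\le2m-2$, and $\|A'_j\psi_M\|_\dagger\prec\delta^{-m}$ for $1\le j\le3$.
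\item[(d)] If $1\le M<K$, then $\|A_-\psi_{M+1}-i\e\Sigma\psi_M\|_\dagger\prec\e^{1/2}\delta^{-C}$. The same holds with $(A^\chi)^*$ and $\Sigma'$ in place of $A_-$ and $\Sigma$.
\end{itemize}
\end{lem}

\begin{proof}
{\it (a)} The case $M=0$ is immediate. For $M\ge1$, the first two bounds follow from \eqref{eq:nu}, since $\nu$ has mass $\prec1$. Removing the last factor $g$ in \eqref{eq:major} gives
\begin{equation}\label{eq:ginv}
\|g(L_0)^{-1}\Psi_\ft\|\prec\e,
\end{equation}
which implies the third. Write $\int_T$ for the integral over the relative momenta of a set $T$ of leaves. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:CS}
\Big(\int_T|\Psi_\ft|\Big)^2\le\int_Tg(E_M)\;\int_Tg(E_M)^{-1}|\Psi_\ft|^2 .
\end{equation}
For $|T|=3$ the first factor is at most $C\e^{-1}$, and \eqref{eq:nu} gives the last bound.

{\it (b)} Under $\nu_x$, the leaf which is split has density $\prec1$; for $M=0$ its density is constant. The projection $\Pi_\omega$ forces the new vertex to satisfy $|x_M+D|\le2\omega$. On the support of $1-\chi$, two of its velocities differ by at most $2\delta$. Such pairs of legs have measure at most $C\delta^{1/2}$. The other $2m-2\ge4$ legs contribute at most $C\omega\ell^2$. Hence $\|\Pi_\omega(A_+-A^\chi)\psi_M\|^2\prec\delta^{1/2}\omega$.

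{\it (c)} For $A'_1$ we use \eqref{eq:K2}. The other operators vanish on $\psi_0$, so let $M\ge1$. Consider a term $A_T\Psi_\ft$, where $|T|\ge2$ and $T$ is as in Lemma \ref{lem:tree}. We apply \eqref{eq:CS}, \eqref{eq:nu}, and the bound on the joint density of $T$. The projection $\Pi_\omega$ again forces $|x_M+D|\le2\omega$, where $D$ is the frequency of the vertex of $A_T$. Thus
\[
\|\Pi_\omega A_T\Psi_\ft\|^2\prec\e^2\delta^{-2m}\sup_x\int\one(|x+D|\le2\omega)\;\sup_{x'}\int_Tg(E_T-x').
\]
Here $E_T$ is the total frequency of $T$, and the outer integral is over all the legs of that vertex.

Suppose that the vertex has $2m$ legs. For $|T|\ge3$, the inner integral is at most $C\e^{-1}$ and the outer one gives $C\omega$. For $|T|=2$, the inner integral is at most $C\e^{-1}b^{-1/2}$. The $2m-2$ new legs then give $C\omega\ell^2$, and $b^{-1/2}$ is integrable. In both cases,
\begin{equation}\label{eq:generic}
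\|A_T\Psi_\ft\|_\dagger\prec\e^{1/2}\delta^{-m}.
\end{equation}
If the vertex has four legs, we use $g\le\e^{-2}$ and Lemma \ref{lem:ps}(iv), and obtain $\delta^{-m}$ instead.

{\it (d)} Let $\ft$ have $M+1$ vertices, and let $|T|=2m-1$. There are three cases.

{\it The leaves in $T$ do not all belong to one vertex.} Then \eqref{eq:generic} applies.

{\it The set $T$ consists of the children of the last vertex.} Let $p$ be their parent, and let $\ft'$ be the tree without this vertex. Then
\[
A_T\Psi_\ft=i\e\,\Psi_{\ft'}\int\frac{a_-a\,\chi}{z-iD},\qquad z=\e^2(s+\Sigma)-iE_M .
\]
Here $|z|\le\Lambda\,g(E_M)^{-1}$, and the derivatives of $z$ in the momenta of the children are $O(\e^2\delta^{-C})$. By \eqref{eq:bv} and \eqref{eq:ginv}, we can replace the integral by $\Sigma(p)$, with an error of norm $\prec\e^2\delta^{-C}$. Summing over $\ft'$ and $p$ gives the term $i\e\Sigma\psi_M$.

{\it The leaves in $T$ all belong to a vertex $r\le M$.} Their relative momenta enter only through the kernel of $A_T$, the factor at the vertex $r$, and the propagators numbered $r,\dots,M+1$. These propagators are $G_i=(\xi_i+y)^{-1}$, where
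\[
y=\e^2\Big(1+\sum_{p\in T}\Sigma(p)\Big)-iD_r .
\]
The numbers $\xi_i$ do not depend on the relative momenta of $T$, and $\Re\xi_i\ge0$. There are at least two such propagators, so their product has the primitive
\[
Q(y)=-\int_0^\infty dt\prod_{i\ge r}(\xi_i+y+t)^{-1}.
\]
Since $|\xi_i+y+t|^2\ge|\xi_i+y|^2+t^2$, integrating the first two factors in $t$ gives $|Q|\le C\ell\prod_{i>r}|G_i|$. Thus \eqref{eq:ibp} removes one propagator:
\[
|A_T\Psi_\ft|\prec\delta^{-C}\e^{M+1}\int_T\prod_{i\ne r}g(E_i).
\]
Apply the Cauchy--Schwarz inequality with weight $g(E_{M+1})$, using $\int_Tg\le C\ell$. Then integrate the vertices from the last to the first. The last gives $\e^2\int g\le C\e^2\ell$, the vertex $r$ gives $C\e^2$, and every other vertex gives $\e^2\int g^2\le C$. Hence $\|A_T\Psi_\ft\|\prec\e^2\delta^{-C}$.

By \eqref{eq:dual}, the errors in the last two cases have $\dagger$-norm $\prec\e\delta^{-C}$. The proof for $(A^\chi)^*$ is the same, with $a_-$ replaced by $a_*\chi$.
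\end{proof}

\subsection{Decay of the last term}

The bounds above lose a power of $\ell$ at each vertex, so they cannot show that $\psi_K$ is small. For this we use the balance between branching and damping.

\begin{lem}\label{lem:tail}
$\|\psi_K\|^2\le\Lambda\,\ell^{-s/(4m\Gamma)}$.
\end{lem}

\begin{proof}
Set $P_M=(\psi_M,\Re\Sigma\,\psi_M)$. By \eqref{eq:psi},
\[
\e^2\big(s\|\psi_{M+1}\|^2+P_{M+1}\big)=\Re\,(\psi_{M+1},i\e A^\chi\psi_M)=\Re\,\big(-i\e(A^\chi)^*\psi_{M+1},\psi_M\big).
\]
For $M\ge1$, we use Lemma \ref{lem:err}(a),(d) and \eqref{eq:dual}. They show that the right side equals $\e^2(\psi_M,\Re\Sigma'\psi_M)$, up to an error $\prec\e^{5/2}\delta^{-C}$. By \eqref{eq:Gamma},
\begin{equation}\label{eq:flux}
s\|\psi_{M+1}\|^2+P_{M+1}\le P_M+\e^{1/4}.
\end{equation}
Since $\psi_M$ has at most $2mM$ legs, $P_M\le2m\Gamma M\|\psi_M\|^2$. Therefore
\[
\Big(1+\frac s{2m\Gamma(M+1)}\Big)P_{M+1}\le P_M+\e^{1/4}.
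\]
By \eqref{eq:major}, $P_1\le\Lambda$. Iterating, we find $P_M\le\Lambda M^{-s/(2m\Gamma)}+M\e^{1/4}$. The claim follows from \eqref{eq:flux} with $M=K-1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prp:approx}]
The bounds on the components of $\psi$ are Lemma \ref{lem:err}(a). From \eqref{eq:psi},
\begin{align*}
(\e^2s-i\cL)\psi={}&\e^2\big(s+A_-GA^\chi\big)h-\big(\e^2\Sigma+i\e A_+\big)\psi_K\\
&-i\e\sum_{M=1}^{K-1}\big(A_-\psi_{M+1}-i\e\Sigma\psi_M\big)-i\e\sum_{M=0}^{K-1}(A_+-A^\chi)\psi_M\\
&-i\Big(c\lambda L_0+\e\sum_{j=2}^{2m-2}A_j+\lambda\sum_{j=1}^3A'_j\Big)\psi .
\end{align*}
By Lemma \ref{lem:err}, the last two lines have $\dagger$-norm
\[
\prec\e\big(\e^{1/2}\delta^{-C}+\delta^{1/4}+\e^\vartheta\delta^{-m}\big).
\]
For small $c_0$, this is $\e$ times a positive power of $\e$. By \eqref{eq:K2} and \eqref{eq:dual}, the terms containing $\psi_K$ have $\dagger$-norm at most $\Lambda\e\|\psi_K\|$. By Lemma \ref{lem:tail}, this is at most $C\e\ell^{-C_1}$ if $s$ is large enough.

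It remains to show that $A_-GA^\chi h\to\cC h$ in $\cF_2$. By \eqref{eq:bv}, we can replace $G$ by $(0^+-iL_0)^{-1}$, with an error $O(\Lambda\e^2\delta^{-C})$. Write $w_i=w(p_i)$ and $h_i=\sigma_ih(k_i)$. For real $h'$, \eqref{eq:adj} and \eqref{eq:root} give
\[
\big(h',A_-(0^+-iL_0)^{-1}A^\chi h\big)=(2m)!\int\frac{\chi|W|^2}{0^+-iD}\Big(\sum_i\pi_ih'_i\Big)\Big(\sum_ih_i\Big),
\]
where
\[
\pi_i=w_i\bar w_i\Big(\prod_{l\ne i}w_l+\prod_{l\ne i}\bar w_l\Big).
\]
Conjugating all the legs changes the sign of $D$ and leaves the rest of the integrand unchanged. So the principal value cancels, and only $\pi\delta(D)$ remains. On $D=0$ we have $\pi_i=\prod_lw_l$. Expressing $W$ in terms of $U$, we obtain the form \eqref{eq:C} with an extra factor $\chi$. Finally, $\chi\to1$ pointwise on $\cR$. The measure $\delta(E)$ has bounded marginals and $h$ is bounded, so the corresponding vectors converge to $\cC h$ in norm.
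\end{proof}

\begin{rem}\label{rem:two}
The condition $m\ge3$ is used in Lemma \ref{lem:ps}(iv) and in Lemma \ref{lem:tree}. For a translation invariant two-spin interaction, the resonant set contains the elastic collisions, in which both particles keep their momenta. These are removed entirely by the cutoff $\chi$. They do not relax the current, but they contribute a logarithmically divergent term to the damping of a single leg. This is why we cannot take $\lambda$ of the order of $\e$.
\end{rem}

\section{Conclusions}\label{sec:concl}

We proved that a weak integrability-breaking perturbation destroys the positive temperature Drude weight, in the limit of small coupling, for an explicit class of translation invariant spin chains with finite range interactions. The weight of the free chain is transferred to a peak of width $\e^2$, whose shape is given by \eqref{eq:peak}. In particular, the Drude weight is discontinuous at the free point. Among the infinitely many conserved quantities $F_f$ of the free chain, only magnetization and energy keep a nonzero long-time correlation in this limit. As far as we know, this is the first published derivation of the golden-rule decay of the current from the Hamiltonian dynamics of such a chain.

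Two problems remain open. One is to prove that $D_\beta=0$ at fixed $\e$, which requires control of times far beyond $\e^{-2}$. The other is to include a two-spin interaction at least as strong as the perturbation, as in the models of \cite{MP}. For this, the elastic collisions of Remark \ref{rem:two} would have to be resummed.

\appendix
\section{Phase space estimates}\label{app:A}

We prove Lemma \ref{lem:ps}. Fixing the charges and the total momentum fixes $\sum\kappa_i$. For two legs, write $\kappa_{1,2}=\bar\kappa\pm y$. Then
\[
E=-2\cos\bar\kappa\cos y,\qquad\partial_yE=v(p_1)-v(p_2),\qquad b=|\cos\bar\kappa| .
\]
This gives (i). It also gives (ii), after fixing the other legs. Moreover, $\int I\sin^2y\,dy\le C\min(1,\omega/b)$, and integrating over $\bar\kappa$ gives (iii).

For (iv), we expand the momentum constraint in a Fourier series. The characteristic function $\varphi$ of $E$ then satisfies
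\[
|\varphi(t)|\le\sum_{n\in\mathbb Z}|J_n(t)|^j,
\]
where $J_n$ are the Bessel functions. We use $\sum_nJ_n^2=1$ and the standard bound
\[
|J_n(t)|\le C\min\big(t^{-1/3},|t^2-n^2|^{-1/4}\big)\le Ct^{-1/4}\big(t^{1/3}+\big||n|-t\big|\big)^{-1/4},\qquad t\ge1 .
\]
For $j\ge5$ this gives $|\varphi(t)|\le Ct^{-4/3}$. Hence $\varphi$ is integrable, and $E$ has a bounded density. For $j=4$ it gives $|\varphi(t)|\le Ct^{-1}\log(2+t)$, where for $|n|>2t$ we used $J_n^4\le Ct^{-1}J_n^2$. Majorizing $I$ by a Fej\'er kernel, we get
\[
\int I\le C\omega\int_{|t|\le1/\omega}|\varphi(t)|\,dt\le C\omega\ell^2 .
\]

For (v), the case $j=2$ follows from (i) by a dyadic decomposition. The case $j\ge3$ follows by integrating $b^{-1/2}$ over the total momentum of two legs. The last bound follows from (iv).

\section{Collision invariants}\label{app:B}

We prove Proposition \ref{prp:inv}. By Lemma \ref{lem:ps}(iv), the measure $\delta(E)$ on $\cR$ has bounded one-leg marginals. Hence $\cC$ is bounded, and it is clearly nonnegative.

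At a regular collision, the two conservation laws can be solved locally for any two of the momenta. In particular, the projections from $\cR$ to $k$ and to $k'$ are submersions. If only one coupling is nonzero, $U$ is a product of a nonzero analytic function of $k$ and one of $k'$. This proves (B) in that case.

Every momentum $k_1$ takes part in a regular collision. To see this, choose $k_2,\dots,k_m$ such that the $m$ velocities are distinct. Since $m\ge3$, the set of all $k'$ with the same total momentum and energy as $k$ has, at $k'=k$, a tangent vector with no zero component. A small displacement in this direction gives a point of $\cR$.

Now assume (B), and let $\cC f=0$. Then
\begin{equation}\label{eq:inv}
\sum_af(k_a)=\sum_af(k'_a)
\end{equation}
almost everywhere on $\cR$. As in \cite{Sp}, we reduce this to a differential relation. Multiply \eqref{eq:inv} by a nonnegative smooth function supported near a regular collision, and integrate over $\cR$ at fixed $k_1$. The marginals of one and of two momenta are smooth. So we obtain $f(k_1)$ as a sum of integrals of $f$ against smooth kernels. Hence $f$ is smooth everywhere, and \eqref{eq:inv} holds on all of $\cR$.

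By Lagrange's rule, at each regular collision there are numbers $b_0,b_1$ such that the derivative of $f$ equals $b_0+b_1\sin(\cdot)$ at all $2m$ momenta. These numbers are determined by $k'_1$ and $k'_2$. Since $m\ge3$, we can keep $k'$ fixed and move $k_1$ through an interval, adjusting $k_2$ and $k_3$. So near every point of the circle, the derivative of $f$ has the form $b_0+b_1\sin k$ with constant coefficients. By connectedness the coefficients are the same everywhere, and periodicity forces $b_0=0$. Thus $f$ is a linear combination of $1$ and $\cos k$. Conversely, these two functions satisfy \eqref{eq:inv}.

\begin{thebibliography}{99}
\bibitem{AH} S. Agmon, L. H\"ormander. Asymptotic properties of solutions of differential equations with simple characteristics. J. Analyse Math. 30 (1976), 1.
\bibitem{Rev} B. Bertini, F. Heidrich-Meisner, C. Karrasch, T. Prosen, R. Steinigeweg, M. \v Znidari\v c. Finite-temperature transport in one-dimensional quantum lattice models. Rev. Mod. Phys. 93 (2021), 025003.
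\bibitem{BGSS} T. Bodineau, I. Gallagher, L. Saint-Raymond, S. Simonella. Long-time correlations for a hard-sphere gas at equilibrium. Comm. Pure Appl. Math. 76 (2023), 3852.
\bibitem{CGT} G. Cannizzaro, M. Gubinelli, F. Toninelli. Gaussian fluctuations for the stochastic Burgers equation in dimension $d\ge2$. Comm. Math. Phys. 405 (2024), 89.
\bibitem{CZP} H. Castella, X. Zotos, P. Prelov\v sek. Integrability and ideal conductance at finite temperatures. Phys. Rev. Lett. 74 (1995), 972.
\bibitem{DH} Y. Deng, Z. Hani. Long time justification of wave turbulence theory. arXiv:2311.10082.
\bibitem{DHM} Y. Deng, Z. Hani, X. Ma. Long time derivation of the Boltzmann equation from hard sphere dynamics. arXiv:2408.07818.
\bibitem{EY} L. Erd\H os, H.-T. Yau. Linear Boltzmann equation as the weak coupling limit of a random Schr\"odinger equation. Comm. Pure Appl. Math. 53 (2000), 667.
\bibitem{FGV} A. J. Friedman, S. Gopalakrishnan, R. Vasseur. Diffusive hydrodynamics from integrability breaking. Phys. Rev. B 101 (2020), 180302.
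\bibitem{JHR} P. Jung, R. W. Helmes, A. Rosch. Transport in almost integrable models: perturbed Heisenberg chains. Phys. Rev. Lett. 96 (2006), 067202.
\bibitem{Ka} T. Kato. Wave operators and similarity for some non-selfadjoint operators. Math. Ann. 162 (1966), 258.
\bibitem{LQSY} C. Landim, J. Quastel, M. Salmhofer, H.-T. Yau. Superdiffusivity of asymmetric exclusion process in dimensions one and two. Comm. Math. Phys. 244 (2004), 455.
\bibitem{LR} E. H. Lieb, D. W. Robinson. The finite group velocity of quantum spin systems. Comm. Math. Phys. 28 (1972), 251.
\bibitem{LM} J. Lukkarinen, M. Marcozzi. Wick polynomials and time-evolution of cumulants. J. Math. Phys. 57 (2016), 083301.
\bibitem{LP} J. Lukkarinen, S. Pirnes. Symmetric and antisymmetric cumulant hierarchies and Wick polynomials of operators. arXiv:2610.31374.
\bibitem{LS1} J. Lukkarinen, H. Spohn. Not to normal order: notes on the kinetic limit for weakly interacting quantum fluids. J. Stat. Phys. 134 (2009), 1133.
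\bibitem{LS2} J. Lukkarinen, H. Spohn. Weakly nonlinear Schr\"odinger equation with random initial data. Invent. Math. 183 (2011), 79.
\bibitem{LFG} A. M. Lunde, K. Flensberg, L. I. Glazman. Three-particle collisions in quantum wires: corrections to thermopower and conductance. Phys. Rev. B 75 (2007), 245418.
\bibitem{MNST} P. S. Madsen, P. T. Nam, H. Spohn, M.-B. Tran. On the asymptotic behavior at the kinetic time of a weakly interacting Fermi gas. arXiv:2605.13499.
\bibitem{MP} V. Mastropietro, M. Porta. Canonical Drude weight for non-integrable quantum spin chains. J. Stat. Phys. 172 (2018), 379.
\bibitem{Pr} T. Prosen. Open XXZ spin chain: nonequilibrium steady state and a strict bound on ballistic transport. Phys. Rev. Lett. 106 (2011), 217206.
\bibitem{PI} T. Prosen, E. Ilievski. Families of quasilocal conservation laws and quantum spin transport. Phys. Rev. Lett. 111 (2013), 057203.
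\bibitem{Sa} M. Salmhofer. Clustering of fermionic truncated expectation values via functional integration. J. Stat. Phys. 134 (2009), 941; arXiv:0809.3517.
\bibitem{Sh} N. Shiraishi. Proof of the absence of local conserved quantities in the XYZ chain with a magnetic field. EPL 128 (2019), 17002.
\bibitem{Sp} H. Spohn. Collisional invariants for the phonon Boltzmann equation. J. Stat. Phys. 124 (2006), 1131.
\bibitem{ZNP} X. Zotos, F. Naef, P. Prelov\v sek. Transport and conservation laws. Phys. Rev. B 55 (1997), 11029.
\end{thebibliography}
\end{document}
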